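\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6.5in, 10in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eg}{\mathbf{E}}
\newcommand{\Cv}{\mathrm{C}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{The logarithmic sine-Gordon model above two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We determine when the sine-Gordon model over the Gaussian field with covariance $-\beta\log|x|$ on $\R^d$, $d\geqslant3$, has an interacting continuum limit. The threshold is $\beta=d+2$, not the value $2d$ given by power counting. Below it, a renormalization group argument constructs a non-Gaussian measure for every positive coupling, in finite and infinite volume. From $d+2$ on, every tuning of the coupling leads to a Gaussian or degenerate limit. We also prove that at fixed cutoff the dual logarithmic gas has no Kosterlitz--Thouless phase, at any temperature or activity.
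\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Initial remarks}

The sine-Gordon model makes sense over a log-correlated field in any dimension $d$, where it is dual to a gas of charges $\pm1$ with logarithmic interaction. We normalize the covariance to $-\beta\log|x|$ and the interaction to $\cos\phi$. Power counting says that the model is superrenormalizable for $\beta<2d$ and suggests a Kosterlitz--Thouless (KT) transition at $2d$. This picture is described in \cite{LRV}, where its ultraviolet half is proved for $d=1$. For $d=2$, where $\beta=4$ is the usual $8\pi$, the subject goes back to \cite{BGN,NRS,DH}. A complete renormalization group construction is given in \cite{Pel}, and later results in the full range include \cite{BRV,Radu}.

Two questions have remained open for $d\geqslant3$. The first is for which $\beta$ the continuum model exists. The closest earlier work is \cite{Vih}, which treats the massless model in arbitrary dimension on part of the range. Absolute bounds on Mayer coefficients in the style of \cite{BK} stop at $\beta=d+1$ (that is, $6\pi$ when $d=2$), and we know of no construction past that value. The second question is whether the gas has a KT phase at fixed cutoff. For $d=3$ it has been used to model monopoles in compact electrodynamics with matter. A transition was predicted in \cite{KNS}, with numerical support in \cite{KSN}, whereas \cite{HS} argued that small dipoles always screen the logarithm. We answer both questions, and the mechanism behind both answers is the dipole screening of \cite{HS}.

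The idea we take from \cite{Pel}, which builds on \cite{DH,Fal}, is its treatment of one fluctuation step. A local term is split by Fourier analysis in the constant mode of the field. The charged parts contract after a complex shift. The neutral part is even, so once its vacuum value is extracted it gains two powers of the scale ratio $L$. In dimension $d$ the neutral part therefore grows like $L^{d-2}$. It is generated by the square of the coupling, which grows like $L^{2d-\beta}$, and the two rates cross at $\beta=d+2$.

The large-field regulators of \cite{Pel} do not carry over, because $\int|\nabla\phi|^2$ is no longer scale invariant. We instead run the flow to a finite order and control the remainder by a backward stochastic equation, as in \cite{GM,Mey}. The coefficients of that equation are unbounded. We get around this with the a priori Gaussian bounds of Fr\"ohlich and Park \cite{FP}. The infrared result combines their correlation inequality with a displacement argument of the kind introduced by Mermin \cite{Mer}.

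\subsection{Structural remarks}

Section \ref{SecRG} contains the ultraviolet analysis and Section \ref{SecScreen} the infrared one; they can be read independently. Both rely on Appendices \ref{AppScale} and \ref{AppGas}, which are short and should be read first. The norms and the estimates on the flow are in Appendices \ref{AppAct} and \ref{AppProofs}, and we point to them when they are needed.

\subsection{The model}

Fix $d\geqslant3$ and $\beta>0$. Let $\chi$ be the smooth, compactly supported, positive definite kernel of Appendix \ref{AppScale}, with $\chi(0)=1$, and put
\begin{equation}
\Gamma_t(x)=\beta\chi(e^tx),\qquad \Cv_{t,s}=\int_t^s\Gamma_r\,\dd r,\qquad \Cv_t=\int_{-\infty}^t(\Gamma_r-\beta\,\I_{r<0})\,\dd r .
\end{equation}
Then $\Cv=\Cv_\infty$ equals $-\beta\log|x|$ plus a constant. We write $(f,h)=\int fh$ and $\Vert f\Vert_{\Cv_t}^2=(f,\Cv_tf)$, where kernels act by convolution. Test functions belong to the space $\mathcal S_0$ of real Schwartz functions with zero integral, and $\mathcal H$ is its completion under $\Vert\cdot\Vert_\Cv$.

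Let $(\Phi_t)_{t\geqslant0}$ be a process of smooth fields with independent centered Gaussian increments, $\Phi_s-\Phi_t$ having covariance $\Cv_{t,s}$. The initial field has $\Phi_0(0)$ uniform on $[0,2\pi)$ and, independently, centered Gaussian differences with covariance $\Cv_0$. For a cutoff $\varepsilon=e^{-T}\leqslant1$ and a bounded Borel coupling $\zeta\geqslant0$ of compact support, define
\begin{equation}\label{model}
V_T(\phi)=\varepsilon^{-\beta/2}\int\zeta(x)\cos\phi(x)\,\dd x,\qquad \langle F\rangle=\frac{\E\big[F\,e^{V_T(\Phi_T)}\big]}{\E\big[e^{V_T(\Phi_T)}\big]} .
\end{equation}
The sine-Gordon measure $\mu[\varepsilon,\zeta]$ is the law of $\Phi_T$ on $\mathcal S_0'$ under $\langle\cdot\rangle$. With $\sigma=d-\beta/2$, a change of variables shows that
\begin{equation}\label{scaling}
\phi\sim\mu[\varepsilon,\zeta]\quad\Longrightarrow\quad\phi(r\,\cdot)\sim\mu\big[\varepsilon/r,\,r^\sigma\zeta(r\,\cdot)\big].
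\end{equation}

By Appendix \ref{AppGas}, these measures satisfy
\begin{equation}\label{tails}
\mu\big(e^{\phi(f)}\big)\leqslant e^{\frac12\Vert f\Vert_\Cv^2},
\end{equation}
and their characteristic functionals increase with $\zeta$. Convergence of measures will mean pointwise convergence of characteristic functionals. By (\ref{tails}) these functionals are equicontinuous, so every limit belongs to a probability measure, moments converge, and $\phi(f)$ extends to $f\in\mathcal H$. If $\zeta$ does not have compact support, $\mu[\varepsilon,\zeta]$ denotes the monotone limit of $\mu[\varepsilon,\zeta\I_\Lambda]$ along balls $\Lambda\uparrow\R^d$. Our first two results describe the continuum limit.

\begin{prop}\label{PropExist}
Let $\beta<d+2$. If $\zeta$ has compact support, then $\mu[\varepsilon,\zeta]$ converges as $\varepsilon\to0$ to a measure $\mu[0,\zeta]$. For any bounded $\zeta\geqslant0$, the limit $\mu[0,\zeta]=\lim_{\Lambda\uparrow\R^d}\mu[0,\zeta\I_\Lambda]$ exists, and it is Euclidean invariant if $\zeta$ is constant. For $f\in\mathcal S_0$, $r\leqslant1$ and $f_r=r^{-d}f(\cdot/r)$,
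\begin{equation}\label{free}
0\leqslant\Vert f\Vert_\Cv^2-\mu[0,\zeta]\big(\phi(f_r)^2\big)\leqslant K r^{1/4},
\end{equation}
with $K$ independent of $r$. If $\zeta$ is bounded away from zero on some ball, then $\mu[0,\zeta]$ is not Gaussian.
\end{prop}

\begin{prop}\label{PropTrivial}
Let $\beta\geqslant d+2$ and $0\leqslant g\in\mathcal C_c^\infty(\R^d)$. Let $z_\varepsilon\geqslant0$ be arbitrary, and suppose that along a sequence $\varepsilon\to0$,
\begin{equation}
\kappa_\varepsilon:=\frac{z_\varepsilon^2}{4d}\int_{|x|\leqslant1}|x|^2e^{\Cv_T(x)}\,\dd x\longrightarrow\kappa\in[0,\infty].
\end{equation}
If $\kappa<\infty$, then $\mu[\varepsilon,z_\varepsilon g]$ converges to the centered Gaussian measure with covariance $(\Cv^{-1}+M)^{-1}$, where $Mh=-\kappa\dv(g^2\nabla h)$. If $\kappa=\infty$, then the variance of $\phi(\dv(gE))$ tends to zero for every smooth vector field $E$.
\end{prop}

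The third result concerns the infinite volume at fixed cutoff.

\begin{prop}\label{PropScreen}
For all $\beta>0$, $\varepsilon\in(0,1]$ and constant $z>0$ there is $K<\infty$ such that the covariance of $\mu[\varepsilon,z]$ is a Fourier multiplier $\hat{\mathrm G}$ with
\begin{equation}
0\leqslant\hat{\mathrm G}(p)\leqslant\min\big\{\hat\Cv_T(p),\,K|p|^{-2}\big\}.
\end{equation}
\end{prop}

In a KT phase the inverse dielectric function $\hat{\mathrm G}/\hat\Cv_T$ stays positive as $p\to0$, and the free energy $-\log\mu\big(e^{i\eta(\phi(x)-\phi(0))}\big)$ of a pair of small test charges $\pm\eta$ grows like $\log|x|$. Both halves of the power counting picture therefore fail.

\begin{cor}
\begin{enumerate}
\item[(i)] Let $\beta\geqslant d+2$ and let $\zeta$ be fixed and bounded away from zero on a ball $B$. Then $\nabla\phi\to0$ in $B$ as $\varepsilon\to0$, in the sense of distributions and in mean square.
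\item[(ii)] For every $\beta,z>0$ and fixed $\varepsilon$, the measure $\mu[\varepsilon,z]$ has $\hat{\mathrm G}(p)/\hat\Cv_T(p)=O(|p|^{d-2})$ as $p\to0$. The variance of $\phi(x)-\phi(0)$ is bounded in $x$, and so is the free energy of a pair of sufficiently small test charges.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), choose a smooth $0\leqslant g\leqslant\zeta$ of compact support which is positive inside $B$, and take $z_\varepsilon=1$. Then $\kappa=\infty$ by (\ref{covbounds}), and variances decrease with the coupling. For (ii), $\hat\Cv_T$ is of order $|p|^{-d}$ near zero and decays rapidly at infinity. Since $d\geqslant3$, $\hat{\mathrm G}$ is integrable, which bounds the variance. The last claim follows from $\cos y\geqslant1-y^2/2$.
\end{proof}

The obvious counterterm does not repair (i). The potential $V_T$ is bounded, and $\exp\big(\frac\kappa2\int g^2|\nabla\Phi_T|^2\big)$ is not integrable once $\kappa$ exceeds a constant independent of $T$. We make no claim about models with further interactions added. Nor do we prove that $\hat{\mathrm G}$ is bounded, which is the finite Debye length predicted in \cite{HS}.

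\section{Renormalization group flow}\label{SecRG}

\subsection{Progressive integration}

Throughout this section $T<\infty$ and $\zeta$ has compact support, unless we say otherwise. Let $\eta_t$ be an auxiliary centered Gaussian field with covariance $\Gamma_t$. For functionals $F,G$ of the field, with derivatives $\D F,\D G$, put
\begin{equation}
\Delta_tF=\E\big[\D^2F[\eta_t,\eta_t]\big],\qquad\{F,G\}_t=\E\big[\D F[\eta_t]\,\D G[\eta_t]\big],\qquad(\nabla_{\!t}G)(x)=\D G[\Gamma_t(x-\cdot)].
\end{equation}
Note that $\{F,G\}_t=\D F[\nabla_{\!t}G]$. The effective potential at scale $e^{-t}$, $0\leqslant t\leqslant T$, is
\begin{equation}
V_t(\phi)=\log\E\big[e^{V_T(\phi+\Phi_T-\Phi_t)}\big].
\end{equation}
Let $\F_t$ be the filtration of $\Phi$. A functional with index $t$ and no argument is evaluated at $\Phi_t$. On $\F_t$, the density of $\langle\cdot\rangle$ is proportional to $e^{V_t}$. By Girsanov's theorem,
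\begin{equation}\label{sde}
\Phi_t=\Phi_0+\int_0^t\nabla_{\!s}V_s\,\dd s+W_t,
\end{equation}
where $W$ has under $\langle\cdot\rangle$ the law that $\Phi-\Phi_0$ has under $\E$. Thus $\Phi$ has the space-time generator $\partial_t+\frac12\Delta_t+\{V_t,\cdot\}_t$. We will use the two identities
\begin{equation}\label{martingales}
\D V_t[h]=\big\langle\D V_T[h]\,\big|\,\F_t\big\rangle,\qquad\partial_TV_t=\big\langle\tfrac12\{V_T,V_T\}_T\,\big|\,\F_t\big\rangle .
\end{equation}
The first is immediate. The second is It\^o's formula, since $T\mapsto V_T(\Phi_T)$ is an $\E$-martingale with quadratic variation $\{V_T,V_T\}_T\,\dd T$.

\subsection{The ansatz}

We approximate $V_t$ by an integral of local activities. Refer to Appendix \ref{AppAct} for their definition, their norms $\Vert\cdot\Vert_{t,\mathfrak h}$, the product $\star$ which localizes $\{\cdot,\cdot\}_t$, and the fluctuation step $\mathcal L_{t,s}$.

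\begin{defn}
Let $N=2d+1$. The truncated flow is given by $u_t^{(1)}(x,\phi)=e^{-\sigma t}\zeta(x)\cos\phi(x)$ and
\begin{equation}\label{flow}
u_t^{(n)}=\frac12\sum_{k=1}^{n-1}\int_t^T\mathcal L_{t,s}\big(u_s^{(k)}\star u_s^{(n-k)}\big)\,\dd s,\qquad2\leqslant n\leqslant N .
\end{equation}
We put $U_t^{(n)}(\phi)=e^{dt}\int u_t^{(n)}(x,\phi)\,\dd x$ and $U_t=\sum_{n\leqslant N}U_t^{(n)}$.
\end{defn}

Each $u^{(n)}_t(x,\cdot)$ vanishes for $x\notin\supp\zeta$. Each $U_t^{(n)}$ is a constant plus a finite sum of integrals of $e^{i(\pm\phi(x_1)\pm\dots\pm\phi(x_n))}$ against bounded kernels of compact support, smooth in $(t,T)$. This justifies the differentiations and the use of It\^o's formula below. By construction $U_T=V_T$, and up to a term that does not depend on the field,
\begin{equation}\label{polchinski}
\partial_tU_t+\tfrac12\Delta_tU_t+\tfrac12\{U_t,U_t\}_t=\mathcal R_t,\qquad\mathcal R_t=\frac12\sum_{k,l\leqslant N<k+l}\{U_t^{(k)},U_t^{(l)}\}_t .
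\end{equation}

The error in the drift of (\ref{sde}) is the random field $w_t=\nabla_{\!t}(V_t-U_t)$. Let $\partial$ denote either the derivative in a fixed direction $h$ or $\partial_T$. Applying $\partial$ to (\ref{polchinski}), we see that the generator maps $\partial U_t$ to $\partial\mathcal R_t+\D\partial U_t[w_t]$. By (\ref{martingales}), $\partial V_t$ is a martingale under $\langle\cdot\rangle$. Its value at $t=T$ is that of $\partial U_t$; for $\partial_T$ this holds up to a constant, because only $n=2$ produces a boundary term in (\ref{flow}). Hence
\begin{equation}\label{bsde}
\partial V_t-\partial U_t=\bigg\langle\int_t^T\big(\partial\mathcal R_s+\D\partial U_s[w_s]\big)\,\dd s\,\bigg|\,\F_t\bigg\rangle .
\end{equation}
This is exact for directional derivatives and holds up to a deterministic constant for $\partial_T$.

\subsection{Analytic control}

The relevant exponents are
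\begin{equation}
\gamma=\max\{\sigma,d-2\},\qquad\theta=\max\big\{\sigma,\tfrac{d-2}2\big\}.
\end{equation}
They satisfy $\gamma\leqslant2\theta$, with strict inequality exactly when $\beta<d+2$. Also $\theta\geqslant\frac12$, so $(N+1)\theta\geqslant d+1$. We measure the coupling by a number $\lambda>0$ such that, with $\lambda_t=\lambda e^{-\theta t}$,
\begin{equation}\label{hyp}
\Vert\zeta\Vert_\infty e^{-\sigma t}\leqslant\lambda_t,\qquad\Vert\zeta\Vert_\infty^2\int_t^Te^{\gamma(s-t)-2\sigma s}\,\dd s\leqslant\lambda_t^2,\qquad0\leqslant t\leqslant T .
\end{equation}
If $\beta<d+2$, we take $\lambda$ to be a constant multiple of $\Vert\zeta\Vert_\infty$. If $\beta\geqslant d+2$ and $T\geqslant1$, we may take $\lambda^2$ to be a constant multiple of $\Vert\zeta\Vert_\infty^2\int_0^Te^{(\beta-d-2)s}\dd s$. For $\zeta=z_\varepsilon g$ this is at most a constant times $\kappa_\varepsilon$, by (\ref{covbounds}).

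We do not assume that $\lambda$ is small. Constants in $\lesssim$ may depend on $d,\beta,\chi$, on the parameters of the norms and on an upper bound for $\lambda$. They never depend on $T$, and they do not depend on $t$ or on $\supp\zeta$ unless this is stated.

\begin{prop}\label{PropFlow}
Assume (\ref{hyp}). Each $u_t^{(n)}$ is an activity at scale $t$ whose radius and degree depend only on $n$, and $\Vert u_t^{(n)}\Vert_{t,\mathfrak h}\lesssim\lambda_t^n$ for every $\mathfrak h$. If $\beta<d+2$ and $\delta=\frac12\min\{1,2\sigma-\gamma\}$, then also
\begin{equation}
\Vert\partial_Tu_t^{(n)}\Vert_{t,\mathfrak h}\lesssim e^{-\delta(T-t)}\lambda_t^n .
\end{equation}
\end{prop}

Write $\Vert\cdot\Vert_{(p)}$ for the $\mathrm L^p$ norm under $\langle\cdot\rangle$. Call a smooth real $h$ \emph{$t$-admissible} if it is supported in a ball of radius $e^{-t}$ and satisfies $|h|\leqslant1$ and $|\nabla h|\leqslant e^t$. The next proposition is the only non-perturbative estimate on the flow.

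\begin{prop}\label{PropRem}
Assume (\ref{hyp}). For all $t$-admissible $h$, all $x$, and any fixed radius and degree $m$,
\begin{equation}\label{rem}
\big\Vert\D(V_t-U_t)[h]\big\Vert_{(1)}\lesssim\lambda_t^{N+1},\qquad\big\Vert(1+[\Phi_t]_{x,t})^m|w_t|_{x,t}\big\Vert_{(1)}\lesssim\lambda_t^N,\qquad\Vert w_t(x)\Vert_{(2)}\lesssim\lambda_t^2 .
\end{equation}
\end{prop}

Both proofs are in Appendix \ref{AppProofs}.

\subsection{Removing the cutoff}

Let $\beta<d+2$. We prove Proposition \ref{PropExist} except for its last sentence.

Apply (\ref{bsde}) with $\partial=\partial_T$, and for the moment let constants depend on $\supp\zeta$. Propositions \ref{PropFlow} and \ref{PropRem}, together with (\ref{cauchy}), (\ref{moments}) and (\ref{product}), give
\begin{equation}
\Vert\partial_T\mathcal R_s\Vert_{(1)}+\big\Vert\D\partial_TU_s[w_s]\big\Vert_{(1)}\lesssim e^{ds}e^{-\delta(T-s)}\lambda_s^{N+1}\lesssim e^{-\delta T}e^{-s/2},
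\end{equation}
and $\Vert\partial_TU_t\Vert_{(1)}\lesssim e^{(d+1)t}e^{-\delta T}$. If $F$ is $\F_t$-measurable and $|F|\leqslant1$, then $\partial_T\langle F\rangle$ is the covariance of $F$ and $\partial_TV_t$. Deterministic constants do not contribute to it, so
\begin{equation}
|\partial_T\langle F\rangle|\lesssim e^{(d+1)t}e^{-\delta T}.
\end{equation}
Hence $\langle e^{i\Phi_t(f)}\rangle$ converges as $T\to\infty$ for each fixed $t$. By Lemma \ref{LemDom},
\begin{equation}\label{tailfield}
\Vert\Phi_T(f)-\Phi_t(f)\Vert_{(2)}^2\leqslant(f,\Cv_{t,\infty}f)\lesssim e^{-dt}\Vert f\Vert_{\mathrm L^2}^2,
\end{equation}
so $\langle e^{i\Phi_T(f)}\rangle$ converges too. Monotonicity in $\zeta$ passes to the limit. The infinite-volume limit therefore exists and does not depend on the exhaustion, which gives Euclidean invariance for constant $\zeta$.

We prove (\ref{free}) for every $f\in\mathrm L^2$ with zero integral and $\int(1+|x|)|f|<\infty$. The left inequality is (\ref{tails}), since $\Vert f_r\Vert_\Cv=\Vert f\Vert_\Cv$. For the right one, choose $t$ with $e^{-t}=\sqrt r$ and use (\ref{sde}):
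\begin{equation}
\Phi_T(f_r)=\Phi_t(f_r)+(W_T-W_t)(f_r)+\int_t^T(\nabla_{\!s}V_s,f_r)\,\dd s .
\end{equation}
Because $|\hat f(p)|\lesssim|p|$, the first term has variance at most $\Vert f_r\Vert^2_{\Cv_t}\lesssim(re^t)^2=r$. The second has variance $\Vert f_r\Vert_{\Cv_T}^2-\Vert f_r\Vert_{\Cv_t}^2$. For the third, $\nabla_{\!s}V_s=\nabla_{\!s}U_s+w_s$ gives $\Vert\nabla_{\!s}V_s(x)\Vert_{(2)}\lesssim\lambda_s$, so its norm is $\lesssim e^{-\theta t}\leqslant r^{1/4}$. These bounds are uniform in $T$ and in $\supp\zeta$, and (\ref{free}) follows.

\subsection{Non-Gaussianity}

We will use that the total charge of an isolated region is an integer. Let $B,B'$ be the unit balls centered at $0$ and at a point $x_0$ with $|x_0|=5$. Put $h=\chi*\I_{|x|\leqslant2}/\!\int\!\chi$ and $h'=h(\cdot-x_0)$. Then $h$ equals $1$ on $B$ and $0$ on $B'$, and the reverse holds for $h'$. Recall the charge distribution $q$ and the expectation $\Eg$ of Appendix \ref{AppGas}.

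\begin{lem}\label{LemCharge}
Let $\beta<d+2$ and $\zeta=a\I_{B\cup B'}$. For small $a>0$ we have $\Eg[q(B)^2]\gtrsim a^2$, uniformly in $T$.
\end{lem}

\begin{proof}
Neutrality gives $q(B')=-q(B)$. Differentiating (\ref{shift}) in the directions $h$ and $h'$,
\begin{equation}
\Eg[q(B)^2]=\big\langle\D V_T[h]\,\D V_T[h']\big\rangle=\big\langle\D V_0[h]\,\D V_0[h']\big\rangle .
\end{equation}
For the second equality we used (\ref{martingales}) and the fact that, given $\F_0$, the fields on $B$ and $B'$ are independent, since $\Cv_{0,T}$ has range $1$. As $h$ is an integral of translates of $\Gamma_0$, Proposition \ref{PropFlow} and the last bound in (\ref{rem}) give
\begin{equation}
\Big\Vert\D V_0[h]+a\int_B\sin\Phi_0\Big\Vert_{(2)}\lesssim a^2,
\end{equation}
and similarly for $h'$. It remains to bound from below, for $x\in B$ and $y\in B'$,
\begin{equation}
2\langle\sin\Phi_0(x)\sin\Phi_0(y)\rangle=\langle\cos(\Phi_0(x)-\Phi_0(y))\rangle-\langle\cos(\Phi_0(x)+\Phi_0(y))\rangle .
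\end{equation}
The first term is $\gtrsim1$ by (\ref{cosh}). Integration by parts in the uniform variable $\Phi_0(0)$ bounds the second by $\frac12\Vert\D V_0[1]\Vert_{(1)}=\frac12\Vert\D V_0[h+h']\Vert_{(1)}\lesssim a$.
\end{proof}

Define $f$ by $\hat f=\hat h/\hat\Cv$. It is a multiple of $(-\Delta)^{d/2}h$, so it is smooth, has zero integral and is $O(|x|^{-2d})$. Thus (\ref{free}) applies to it. Define $f^T$ by $\hat f^T=\hat h/\hat\Cv_T$. For $T\geqslant1$ we have $|\hat h|\lesssim\hat\chi\lesssim\hat\Cv_T$ by (\ref{cm}), and dominated convergence gives $\Vert f^T-f\Vert_{\Cv_T}\to0$. Apply (\ref{cosh}) to $\tau\Phi_T(f^T)$ and let $T\to\infty$. Since $\cosh(\tau n)-1\geqslant n^2(\cosh\tau-1)$ for integers $n$, Lemma \ref{LemCharge} yields
\begin{equation}\label{lower}
e^{\frac12\tau^2\Vert f\Vert_\Cv^2}\,\mu[0,a\I_{B\cup B'}]\big(e^{i\tau\phi(f)}\big)=\lim_{T\to\infty}\Eg\big[\cosh(\tau q(B))\big]\geqslant1+ca^2(\cosh\tau-1)
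\end{equation}
for small $a$ and all real $\tau$, with $c>0$ independent of both.

Now let $\zeta\geqslant z>0$ on a ball, which we may center at the origin; $\zeta$ need not have compact support. Suppose that $\mu[0,\zeta]$ is Gaussian. It is centered by symmetry. For small $r$ we have $\zeta\geqslant z\I_{r(B\cup B')}$. Then (\ref{free}), monotonicity in the coupling, (\ref{scaling}) and (\ref{lower}) give
\begin{equation}
e^{\frac12K\tau^2r^{1/4}}\geqslant e^{\frac12\tau^2\Vert f\Vert_\Cv^2}\,\mu[0,\zeta]\big(e^{i\tau\phi(f_r)}\big)\geqslant1+cz^2r^{2\sigma}(\cosh\tau-1).
\end{equation}
Take $\tau=r^{-1/8}$ and let $r\to0$. The left side is constant and the right side diverges. This contradiction completes the proof of Proposition \ref{PropExist}.

\subsection{At and above the threshold}

We prove Proposition \ref{PropTrivial}, first for $\kappa<\infty$. Then (\ref{hyp}) holds with a fixed $\lambda$. Also $z_\varepsilon\to0$, because the integral in $\kappa_\varepsilon$ diverges. Constants may now depend on $g$.

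\emph{The limit of the flow.} Fix $t$ and a smooth complex field $\phi$. Clearly $u_t^{(1)}\to0$. For $n=2$, the integral (\ref{flow}) can be computed. Up to a term independent of $\phi$,
\begin{align}
e^{dt}u_t^{(2)}(x,\phi)=\tfrac14z_\varepsilon^2e^{\beta t}g(x)\int g(x+y)\Big[&\big(e^{\Cv_{t,T}(y)}-1\big)\big(\cos(\phi(x+y)-\phi(x))-1\big)\nonumber\\
&+\big(e^{-\Cv_{t,T}(y)}-1\big)\cos(\phi(x+y)+\phi(x))\Big]\dd y .
\end{align}
The second line contributes $O(z_\varepsilon^2)$, since $\Cv_{t,T}\geqslant0$. We have $\Cv_T=\Cv_t+\Cv_{t,T}$ and $\Cv_t(0)=\beta t$, so the rotation invariant measures $z_\varepsilon^2e^{\beta t}(e^{\Cv_{t,T}(y)}-1)|y|^2\dd y$ converge to $4d\kappa\,\delta_0$. The right side therefore tends to $-\frac\kappa2g(x)^2\,\nabla\phi(x)\cdot\nabla\phi(x)$.

For $n\geqslant3$, the integrand of (\ref{flow}) has norm $\lesssim e^{\gamma(s-t)}\lambda_s^n$, which is integrable on $[t,\infty)$. By Cauchy's formula and dominated convergence, pointwise convergence modulo constants passes through $\star$ and $\mathcal L_{t,s}$. So by induction all $U_t^{(n)}$ converge modulo constants, and for $n\geqslant3$ the limits satisfy the recursion with $T=\infty$. The odd orders vanish. The limit of order $2k$ is a quadratic form $-\frac12(\phi,M_t^{(k)}\phi)$, where
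\begin{equation}
M_t^{(1)}=M,\qquad M_t^{(k)}=-\sum_{j=1}^{k-1}\int_t^\infty M_s^{(j)}\Gamma_sM_s^{(k-j)}\,\dd s=M(-\Cv_{t,\infty}M)^{k-1}
\end{equation}
on smooth functions. The last equality is checked by differentiating in $t$. Put $M_t=\sum_{2k\leqslant N}M_t^{(k)}$.

For fixed smooth $h$, the functions $\D U_t(\cdot)[h]$ are periodic, locally equicontinuous and polynomially bounded in $\nabla\phi$, uniformly in $T$. By Lemma \ref{LemDom}, the laws of $\nabla\Phi_t$ are tight in the local smooth topology and have bounded moments. Therefore
\begin{equation}\label{linear}
\big\Vert\D U_t[h]+\Phi_t(M_th)\big\Vert_{(1)}\longrightarrow0\qquad\text{as }T\to\infty .
\end{equation}

\emph{Identifying the measure.} Let $\mu$ be any subsequential limit of $\mu[\varepsilon,z_\varepsilon g]$; such limits exist by equicontinuity. For $f,f'\in\mathcal S_0$, Gaussian integration by parts gives
\begin{equation}
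\big\langle(\Phi_t(f)-\D V_t[h_t])\,e^{i\Phi_t(f')}\big\rangle=i(f',\Cv_tf)\big\langle e^{i\Phi_t(f')}\big\rangle,\qquad h_t=\Cv_tf-(\Cv_0f)(0).
\end{equation}
Near $\supp g$, the function $h_t$ is a sum of $O(e^{dt})$ $t$-admissible functions. By (\ref{rem}), replacing $V_t$ by $U_t$ thus costs $O(e^{-t})$. Let $T\to\infty$, using (\ref{linear}) and (\ref{tailfield}), and then let $t\to\infty$. Since $\Vert\Cv_{t,\infty}\Vert_{\mathrm L^1}\to0$, we have $M_th_t\to M\Cv f$ in $\mathcal C_c^\infty$. We obtain
\begin{equation}\label{stein}
\mu\big(\phi(f+M\Cv f)\,e^{i\phi(f')}\big)=i(f',\Cv f)\,\mu\big(e^{i\phi(f')}\big).
\end{equation}
The operator $M\Cv$ is symmetric and non-negative on $\mathcal H$. It is bounded by the Sobolev inequality $\Vert\nabla\Cv f\Vert_{\mathrm L^d}\lesssim\Vert f\Vert_\Cv$. So (\ref{stein}) extends to $f\in\mathcal H$, and we may take $f=(1+M\Cv)^{-1}k$ and $f'=\tau k$. This gives
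\begin{equation}
\partial_\tau\mu\big(e^{i\tau\phi(k)}\big)=-\tau\,\big(k,\Cv(1+M\Cv)^{-1}k\big)\,\mu\big(e^{i\tau\phi(k)}\big).
\end{equation}
Hence $\mu$ is the stated Gaussian measure, and the whole sequence converges.

\emph{Infinite $\kappa$.} For finite $\kappa>0$ and $k=\dv(gE)$, the limiting variance is
\begin{equation}
\sup_h\Big\{2(k,h)-(h,\Cv^{-1}h)-\kappa\int g^2|\nabla h|^2\Big\}\leqslant\frac1\kappa\int_{\supp g}|E|^2 .
\end{equation}
If $\kappa_\varepsilon\to\infty$, compare with the eventually smaller couplings $z_\varepsilon\sqrt{\kappa'/\kappa_\varepsilon}$ by Lemma \ref{LemGin}, and let $\kappa'\to\infty$. This completes the proof of Proposition \ref{PropTrivial}.

\section{The screening bound}\label{SecScreen}

We prove Proposition \ref{PropScreen} by polarizing the gas, moving positive and negative charges in opposite directions. By (\ref{scaling}) we may take $T=0$. Let $\zeta=z\I_\Lambda$ for a ball $\Lambda$, and let $\mathfrak n=\sum_i\delta_{x_i}$ count the particles without their signs.

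By (\ref{gas}), $\Eg[e^{\mathfrak n(k)}]$ is the ratio of the partition functions with couplings $\zeta e^k$ and $\zeta$. So on $\Lambda$ the mean of $\mathfrak n$ has density $\rho_\Lambda(x)=z\langle\cos\Phi_0(x)\rangle\leqslant z$, and its covariance is
\begin{equation}\label{density}
\rho_\Lambda(x)\delta(x-y)+z^2\langle\cos\Phi_0(x);\cos\Phi_0(y)\rangle .
\end{equation}
This is a non-negative measure by Lemma \ref{LemGin}, and its integral over $y$ is $z\partial_z\rho_\Lambda(x)$.

\begin{lem}\label{LemDisplace}
There is $K_0=K_0(d,\beta,\chi)$ such that for $f\in\mathcal S_0$ and every smooth vector field $v$ compactly supported inside $\Lambda$,
\begin{equation}
\langle\Phi_0(f)^2\rangle\leqslant\Vert f-\dv(\rho_\Lambda v)\Vert_{\Cv_0}^2+K_0z\int\Big((1+\partial_z\rho_\Lambda)|v|^2+|\nabla v|^2\Big).
\end{equation}
\end{lem}

\begin{proof}
For small $\tau$, the maps $x\mapsto x\pm\tau v(x)$ are diffeomorphisms of $\Lambda$. Substitute $x_i+\tau q_iv(x_i)$ for $x_i$ in (\ref{gas}), and write $q^\tau$ for the displaced charge distribution. Jensen's inequality gives
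\begin{equation}
-\log\langle e^{i\tau\Phi_0(f)}\rangle\leqslant\Eg\Big[\tfrac12\Vert q^\tau+\tau f\Vert_{\Cv_0}^2-\tfrac12\Vert q\Vert_{\Cv_0}^2-\sum_i\log\det\big(1+\tau q_i\nabla v(x_i)\big)\Big].
\end{equation}
Both sides vanish at $\tau=0$. Both are smooth in $\tau$, since $\Cv_0$ is smooth and the particle number has all moments. Comparing second derivatives,
\begin{equation}
\langle\Phi_0(f)^2\rangle\leqslant\Eg\,\Vert f-\dv(\mathfrak nv)\Vert_{\Cv_0}^2+\Eg\int\nabla^2(\Cv_0q)(x)[v(x),v(x)]\,q(\dd x)+\int\rho_\Lambda|\nabla v|^2 .
\end{equation}

The first term equals $\Vert f-\dv(\rho_\Lambda v)\Vert_{\Cv_0}^2$ plus the integral of $-v(x)\cdot\nabla^2\Cv_0(x-y)v(y)$ against (\ref{density}). Since $\nabla^2\Cv_0$ is bounded and (\ref{density}) is non-negative and symmetric, that integral is at most a constant times $\int|v|^2z\partial_z\rho_\Lambda$.

For the second term, Gaussian integration by parts and (\ref{shift}) give
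\begin{equation}
\Eg\big[\nabla^2(\Cv_0q)(y)\,q(\dd x)\big]=z\big\langle\nabla^2\Phi_0(y)\sin\Phi_0(x)\big\rangle\,\dd x .
\end{equation}
Both sides are continuous in $y$, so we may put $y=x$. By Lemma \ref{LemDom}, the second term is then at most a constant times $z\int|v|^2$.
\end{proof}

By Lemma \ref{LemGin}, $\rho_\Lambda(x)$ increases with $\Lambda$ and with $z$. Its limit $\rho(z)$ as $\Lambda\uparrow\R^d$ does not depend on the exhaustion, hence not on $x$. It is positive, because $\int\rho_\Lambda$ is the mean number of particles.

We have no bound on $\partial_z\rho_\Lambda$ at a given activity, but we do have one on average. Let $E$ be a smooth vector field of compact support. For $z'\in[z/2,z]$, the variance of $\phi(\dv E)$ under $\mu[1,z]$ is at most its variance under $\mu[1,z'\I_\Lambda]$. Apply Lemma \ref{LemDisplace} at activity $z'$ with $f=\dv E$ and $v=E/\rho(z')$, and average over $z'$.

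The first term of the lemma is at most a constant times $\big(\int|E|\,(1-\rho_\Lambda/\rho(z'))\big)^2$. Its average tends to zero as $\Lambda\uparrow\R^d$, by dominated convergence. In the second term $\rho(z')\geqslant\rho(z/2)$, and the average of $\partial_{z'}\rho_\Lambda(x)$ is at most $2$. Hence
\begin{equation}\label{polar}
\mu[1,z]\big(\phi(\dv E)^2\big)\leqslant\frac{3K_0z}{\rho(z/2)^2}\int\big(|E|^2+|\nabla E|^2\big).
\end{equation}

The covariance of $\mu[1,z]$ is translation invariant and is dominated by $\Cv_0$. It is therefore a multiplier with $0\leqslant\hat{\mathrm G}\leqslant\hat\Cv_0$. The bound (\ref{polar}) extends to Schwartz vector fields. Taking gradients for $E$, we find that $\hat{\mathrm G}(p)$ is at most a constant times $1+|p|^{-2}$. For $|p|\geqslant1$ we use $\hat\Cv_0(p)\lesssim|p|^{-d}$ instead. This proves Proposition \ref{PropScreen}.

\appendix

\section{Scale decomposition}\label{AppScale}

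Let $\mathsf b\geqslant0$ be a nonzero, smooth, radially nonincreasing function supported in the ball of radius $\frac12$. Define $\chi$ by $x\chi(x)=-c\,\nabla(\mathsf b*\mathsf b)(x)$, with $c>0$ chosen so that $\chi(0)=1$. Then $\chi$ is smooth, radial, non-negative and supported in the unit ball. Moreover $\nabla\hat\chi(p)=-c\,p\,\hat{\mathsf b}(p)^2$, so $\hat\chi$ is non-negative and radially nonincreasing. Since $\hat\Gamma_t(p)=\beta e^{-dt}\hat\chi(e^{-t}p)$, it follows that
\begin{equation}\label{cm}
\hat\Cv_{t,t+1}\geqslant e^{-d}\,\hat\Gamma_t .
\end{equation}
The following facts are read off from the definitions. The multiplier $\hat\Cv$ is a constant times $|p|^{-d}$. The kernel $\Cv_{t,s}$ is non-negative, vanishes for $|x|\geqslant e^{-t}$, and has $\Cv_{t,s}(0)=\beta(s-t)$. Finally,
\begin{equation}\label{covbounds}
|\partial^\alpha\Cv_{t,s}|+|\partial^\alpha\Cv_s|\lesssim e^{|\alpha|s}\quad(|\alpha|\geqslant1),\qquad e^{\Cv_T(x)}\asymp\max\{|x|,e^{-T}\}^{-\beta}\quad(|x|\leqslant1).
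\end{equation}

\section{The gas \texorpdfstring{\&}{and} its correlation inequalities}\label{AppGas}

The results of this appendix are those of \cite{FP}, which adapts Ginibre's method. We include the short proofs.

Expand $e^{V_T}$ in powers of $\zeta$. The average over $\Phi_0(0)$ removes all configurations that are not neutral. With $q=\sum_iq_i\delta_{x_i}$ and $f\in\mathcal S_0$,
\begin{equation}\label{gas}
\E\big[e^{i\Phi_T(f)+V_T(\Phi_T)}\big]=\sum_{n\geqslant0}\frac1{n!}\sum_{\substack{q_i=\pm1\\ \sum q_i=0}}\int e^{-\frac12\Vert q+f\Vert_{\Cv_T}^2}\prod_{i=1}^n\tfrac12\varepsilon^{-\beta/2}\zeta(x_i)\,\dd x_i .
\end{equation}
At $f=0$ these non-negative weights define a probability law for $q$, symmetric under $q\mapsto-q$. We write $\Eg$ for its expectation. The same expansion shows that for continuous $h$,
\begin{equation}\label{shift}
\E\big[e^{V_T(\Phi_T+h)}\big]=\E\big[e^{V_T(\Phi_T)}\big]\,\Eg\big[e^{iq(h)}\big].
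\end{equation}

\begin{lem}\label{LemDom}
Let $X$ lie in the real Gaussian space spanned by the variables $\Phi_t(x)-\Phi_0(0)$, and put $k(x)=\E[X\Phi_T(x)]$. Then $\langle e^X\rangle\leqslant e^{\frac12\E[X^2]}$ and
\begin{equation}\label{cosh}
\langle e^{iX}\rangle=e^{-\frac12\E[X^2]}\,\Eg[\cosh q(k)] .
\end{equation}
In particular $\langle X^2\rangle\leqslant\E[X^2]$, and $\langle|X|^p\rangle\lesssim\E[X^2]^{p/2}$ for each $p$.
\end{lem}

\begin{proof}
The Cameron--Martin formula and (\ref{shift}) give $\langle e^{\tau X}\rangle=e^{\frac12\tau^2\E[X^2]}\Eg[e^{i\tau q(k)}]$ for real $\tau$. Both sides are entire in $\tau$. Take $\tau=1$ and $\tau=i$.
\end{proof}

\begin{lem}\label{LemGin}
Let each of $\nu,\nu'$ be either an element of $\mathcal S_0$ or a unit point mass. Then the covariance $\langle\cos\Phi_T(\nu);\cos\Phi_T(\nu')\rangle$ is non-negative. Consequently $\langle\cos\Phi_T(\nu)\rangle$ increases with $\zeta$, and $\langle\Phi_T(f)^2\rangle$ decreases with $\zeta$.
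\end{lem}

\begin{proof}
All the functionals are $2\pi$-periodic in $\Phi_0(0)$. We may therefore make this variable centered Gaussian and send its variance to infinity at the end. Write the covariance using two independent copies $\phi,\phi'$ of $\Phi_T$. The fields $\psi_\pm=\frac12(\phi\pm\phi')$ are then independent and identically distributed. Use $\cos\phi+\cos\phi'=2\cos\psi_+\cos\psi_-$ and $\cos\phi-\cos\phi'=-2\sin\psi_+\sin\psi_-$, and expand the exponential. Every term is a square with a non-negative coefficient. The first consequence follows by differentiating in $\zeta$, and the second by taking $\nu=\tau f$ with $\tau\to0$.
\end{proof}

\section{Activities}\label{AppAct}

\subsection{Norms}

Given a radius $R\geqslant1$, define for complex $\mathcal C^1$ fields
\begin{equation}
[\phi]_{x,t}=e^{-t}\sup_{|y-x|\leqslant Re^{-t}}|\nabla\phi(y)|,\qquad|\phi|_{x,t}=[\phi]_{x,t}+\sup_{|y-x|\leqslant Re^{-t}}|\phi(y)| .
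\end{equation}
An \emph{activity} at scale $t$, of radius $R$ and degree $m\geqslant2$, is a function $u(x,\phi)$, measurable in $x$, with the following properties. It is an entire function of the restriction of $\phi$ to the ball $|y-x|\leqslant Re^{-t}$. It is invariant under $\phi\mapsto-\phi$ and $\phi\mapsto\phi+2\pi$. For every $\mathfrak h>0$ it has finite norm
\begin{equation}
\Vert u\Vert_{t,\mathfrak h}=\sup_x\ \sup_{|\mathrm{Im}\,\phi|_{x,t}\leqslant\mathfrak h}\frac{|u(x,\phi)|}{(1+[\phi]_{x,t})^m}.
\end{equation}
Increasing $R$ or $m$ does not increase the norm. We only work to order $N$, so all three parameters may grow from one order to the next. Cauchy's estimate gives, for $|\mathrm{Im}\,\phi|_{x,t}\leqslant\mathfrak h$,
\begin{equation}\label{cauchy}
\big|\D^ju(x,\phi)[h_1,\dots,h_j]\big|\lesssim\Vert u\Vert_{t,\mathfrak h+j}\,(1+[\phi]_{x,t})^m\prod_{i=1}^j|h_i|_{x,t}.
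\end{equation}

The weights are harmless on average. By (\ref{covbounds}), $e^{-|\alpha|t}\partial^\alpha\Phi_t(y)$ has bounded variance under $\E$ for each $|\alpha|\geqslant1$. Sobolev's inequality on the rescaled ball and Lemma \ref{LemDom} then give, for each $p$ and all $t\leqslant s$,
\begin{equation}\label{moments}
\big\langle[\Phi_t]_{x,t}^p\big\rangle+\E\big[[\Phi_s-\Phi_t]_{x,s}^p\big]+\E\big[|\eta_t|_{x,t}^p\big]\lesssim1 .
\end{equation}

The product of two activities at scale $t$ is
\begin{equation}
(u\star u')(x,\phi)=e^{dt}\int\E\big[\D u(x,\phi)[\eta_t]\,\D u'(y,\phi)[\eta_t]\big]\,\dd y .
\end{equation}
Thus $e^{dt}\int u\star u'=\{e^{dt}\int u,\,e^{dt}\int u'\}_t$. By the finite range of $\Gamma_t$, only $|y-x|\leqslant(R+R'+1)e^{-t}$ contributes. So $u\star u'$ is an activity of radius $R+2R'+1$ and degree $m+m'$, and (\ref{cauchy}) and (\ref{moments}) give
\begin{equation}\label{product}
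\Vert u\star u'\Vert_{t,\mathfrak h}\lesssim\Vert u\Vert_{t,\mathfrak h+1}\Vert u'\Vert_{t,\mathfrak h+1}.
\end{equation}

\subsection{The fluctuation step}

Split an activity into charge sectors:
\begin{equation}
u=\sum_{k\in\mathbb Z}u_k,\qquad u_k(x,\phi)=\frac1{2\pi}\int_0^{2\pi}e^{-ika}u(x,\phi+a)\,\dd a .
\end{equation}
Each $u_k$ obeys the same pointwise bounds as $u$, and $u_k(x,\phi+a)=e^{ika}u_k(x,\phi)$ for all complex $a$. For an activity $u$ at scale $s\geqslant t$, with $L=e^{s-t}$ and $\psi=\Phi_s-\Phi_t$, define
\begin{equation}
(\mathcal L_{t,s}u)(x,\phi)=L^d\big(\E[u(x,\phi+\psi)]-\E[u_0(x,\psi)]\big).
\end{equation}
The second term extracts the vacuum energy. The next lemma is the $d$-dimensional form of the charged and neutral estimates of \cite[Appendix C.2]{Pel}.

\begin{lem}\label{LemStep}
$\mathcal L_{t,s}u$ is an activity at scale $t$ with the same radius and degree as $u$. For every $\mathfrak h$ there is $\mathfrak h'$, independent of $s$ and $t$, such that
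\begin{equation}
\Vert\mathcal L_{t,s}u\Vert_{t,\mathfrak h}\lesssim\big(L^{d-2}+L^{d-\beta/2}\big)\Vert u\Vert_{s,\mathfrak h'}\lesssim e^{\gamma(s-t)}\Vert u\Vert_{s,\mathfrak h'} .
\end{equation}
\end{lem}

\begin{proof}
Only the bound needs an argument. Fix $x$ and $\phi$ with $|\mathrm{Im}\,\phi|_{x,t}\leqslant\mathfrak h$. For any field write $\tilde\phi=\phi-\phi(x)$.

\emph{Neutral sector.} Put $a=|\tilde\phi|_{x,s}$, so that $a\leqslant(R+1)L^{-1}[\phi]_{x,t}$. The function $F(\tau)=\E[u_0(x,\psi+\tau\tilde\phi)]$ is entire. It is even, because $u_0$ is even and $\psi$ is symmetric. We must bound $F(1)-F(0)$. If $a\leqslant1$, then (\ref{moments}) gives $|F|\lesssim\Vert u\Vert_{s,1}$ on the disc $|\tau|\leqslant1/a$. Since $F'(0)=0$, the Schwarz lemma gives $|F(1)-F(0)|\lesssim a^2\Vert u\Vert_{s,1}$. If $a>1$, then directly $|F(1)|+|F(0)|\lesssim a^m\Vert u\Vert_{s,2\mathfrak h}$. As $m\geqslant2$, in both cases
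\begin{equation}
|F(1)-F(0)|\lesssim L^{-2}(1+[\phi]_{x,t})^m\Vert u\Vert_{s,2\mathfrak h+1}.
\end{equation}

\emph{Charged sectors.} By symmetry it suffices to treat $k\geqslant1$. Let $H=\Cv_{t,s}(x-\cdot)$. Then $H(x)=\beta\log L$, and $|\tilde H|_{x,s}\lesssim1$ by (\ref{covbounds}). For real $\tau$, the Cameron--Martin formula reads
\begin{equation}
\E[u_k(x,\phi+\psi)]=e^{-\frac12\tau^2H(x)}\,\E\big[e^{-\tau\psi(x)}u_k(x,\phi+\psi+\tau H)\big].
\end{equation}
Both sides are entire in $\tau$. Take $\tau=i$ and pull the constant $i(H(x)+1)$ out of the argument of $u_k$:
\begin{align}
\big|\E[u_k(x,\phi+\psi)]\big|&\leqslant e^{-k}L^{-\beta(k-1/2)}\,\E\big|u_k\big(x,\phi+\psi+i(\tilde H-1)\big)\big|\nonumber\\
&\lesssim e^{-k}L^{-\beta/2}(1+[\phi]_{x,t})^m\Vert u\Vert_{s,\mathfrak h'} .
\end{align}
Here $\mathfrak h'-\mathfrak h$ is a constant. Summing over $k$ and multiplying by $L^d$ finishes the proof.
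\end{proof}

\section{Proofs of the flow estimates}\label{AppProofs}

\subsection{Proof of Proposition \ref{PropFlow}}

We use induction on $n$, proving each bound for all $\mathfrak h$ at once. For $n=1$ the bound is the first condition in (\ref{hyp}). For $n=2$ it follows from Lemma \ref{LemStep}, (\ref{product}) and the second condition. For $n\geqslant3$ we have $n\theta>\gamma$, so
\begin{equation}
\Vert u_t^{(n)}\Vert_{t,\mathfrak h}\lesssim\int_t^Te^{\gamma(s-t)}\lambda_s^n\,\dd s\lesssim\lambda_t^n .
\end{equation}

Now let $\beta<d+2$, so that $\theta=\sigma$ and $\gamma+\delta<2\sigma$. We have $\partial_Tu_t^{(1)}=0$ and $\partial_Tu_t^{(2)}=\frac12\mathcal L_{t,T}(u_T^{(1)}\star u_T^{(1)})$. The norm of the latter is $\lesssim e^{\gamma(T-t)}\lambda_T^2\leqslant e^{-\delta(T-t)}\lambda_t^2$. For $n\geqslant3$ there is no boundary term, because $u_T^{(k)}=0$ for $k\geqslant2$. Hence, inductively,
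\begin{equation}
\Vert\partial_Tu_t^{(n)}\Vert_{t,\mathfrak h}\lesssim\int_t^Te^{\gamma(s-t)}e^{-\delta(T-s)}\lambda_s^n\,\dd s\lesssim e^{-\delta(T-t)}\lambda_t^n .
\end{equation}

\subsection{Proof of Proposition \ref{PropRem}}

\emph{An a priori bound.} Let $h=(\partial^\alpha\chi)(e^t(x-\cdot))$. We claim that $\Vert\D V_t[h]\Vert_{(4)}\lesssim1$ for each $\alpha$. If $T-t\leqslant1$, this follows from (\ref{martingales}), because
\begin{equation}
|\D V_T[h]|\lesssim\Vert\zeta\Vert_\infty e^{\beta T/2-dt}\lesssim\lambda_T .
\end{equation}
If $T-t>1$, then (\ref{cm}) gives $\int|\hat h|^2/\hat\Cv_{t,t+1}\lesssim\int|p|^{2|\alpha|}\hat\chi(p)\,\dd p$. So there is a variable $X$ in the Gaussian space of $\Phi_{t+1}-\Phi_t$ with $\E[X^2]\lesssim1$ and $\E[X\Phi_T(\cdot)]=h$. Integration by parts gives $\D V_t[h]=\langle X\,|\,\F_t\rangle$, and the claim follows from Lemma \ref{LemDom}. The same bound holds for $\D U_t[h]$, by Proposition \ref{PropFlow}, (\ref{cauchy}) and (\ref{moments}).

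Let $Y(t)$ be the supremum of $\Vert\D(V_t-U_t)[h]\Vert_{(1)}$ over $t$-admissible $h$. For fixed $T$ it is a bounded function of $t$. The rescaled derivatives $e^{-|\alpha|t}\partial^\alpha w_t(x)$ equal $\beta\,\D(V_t-U_t)[h]$ with $h$ as above, and such an $h$ is a bounded multiple of a $t$-admissible function. The embedding $\mathrm W^{d+1,1}\subset\mathcal C^1$ on the rescaled ball therefore gives
\begin{equation}\label{wbounds}
\big\Vert|w_t|_{x,t}\big\Vert_{(1)}\lesssim Y(t),\qquad\big\Vert|w_t|_{x,t}\big\Vert_{(4)}\lesssim1 .
\end{equation}

\emph{Large fields.} Put $G=(1+[\Phi_t]_{x,t})^m$. Distinguishing whether or not $G\leqslant\lambda_t^{-1/2}$, we have $G\leqslant\lambda_t^{-1/2}+\lambda_t^{N+1}G^{2N+3}$. By (\ref{wbounds}), (\ref{moments}) and Cauchy--Schwarz,
\begin{equation}\label{large}
\big\Vert G\,|w_t|_{x,t}\big\Vert_{(1)}\lesssim\lambda_t^{-1/2}Y(t)+\lambda_t^{N+1}.
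\end{equation}

\emph{Closing the estimate.} Let $h$ be $s$-admissible, supported in a ball centered at $x$. Only activities based within distance $O(e^{-s})$ of $x$ depend on $h$. For a large enough radius and degree, Proposition \ref{PropFlow}, (\ref{cauchy}) and (\ref{product}) thus give
\begin{equation}
|\D\mathcal R_s[h]|+\big|\D^2U_s[h,w_s]\big|\lesssim(1+[\Phi_s]_{x,s})^m\big(\lambda_s^{N+1}+\lambda_s|w_s|_{x,s}\big).
\end{equation}
By (\ref{moments}) and (\ref{large}), the expectation of the right side is $\lesssim\lambda_s^{N+1}+\lambda_s^{1/2}Y(s)$. For $s\geqslant t$, a partition of unity writes any $t$-admissible function as a sum of $O(e^{d(s-t)})$ $s$-admissible ones. Inserting this in (\ref{bsde}),
\begin{equation}
e^{dt}Y(t)\lesssim\int_t^Te^{ds}\lambda_s^{N+1}\,\dd s+\int_t^T\lambda_s^{1/2}\,e^{ds}Y(s)\,\dd s .
\end{equation}
Since $(N+1)\theta\geqslant d+1$, the first integral is $\lesssim e^{dt}\lambda_t^{N+1}$, which decreases in $t$. Also $\int_0^\infty\lambda_s^{1/2}\dd s\lesssim1$. Gr\"onwall's inequality, run backward from $T$, gives $Y(t)\lesssim\lambda_t^{N+1}$. This is the first bound in (\ref{rem}), and the second follows from (\ref{large}). For the third, interpolate in (\ref{wbounds}) and use $N\geqslant7$:
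\begin{equation}
\Vert w_t(x)\Vert_{(2)}\leqslant\Vert w_t(x)\Vert_{(1)}^{1/3}\,\Vert w_t(x)\Vert_{(4)}^{2/3}\lesssim\lambda_t^{(N+1)/3}\lesssim\lambda_t^2 .
\end{equation}

\end{document}
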